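\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\K{\mathbb{K}}
\newcommand\w{\wedge}
\newcommand\cc{\check}
\newcommand\ep{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{SYZ mirror symmetry beyond solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mirror of a compact semi-flat type IIA six-manifold is finitely covered by a solvmanifold exactly when the fundamental group is virtually solvable, and that in this case the list of Bedulli and Vannini is exhaustive. We then construct compact semi-flat supersymmetric mirror pairs of dimension six whose fundamental groups surject onto free groups and whose Bott-Chern and Tseng-Yau numbers are arbitrarily large.
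\end{abstract}

\maketitle

\section{Introduction}

According to Strominger, Yau and Zaslow \cite{SYZ}, mirror manifolds should carry dual Lagrangian torus fibrations. Lau, Tseng and Yau \cite{LTY} gave this principle a non-K\"ahler form. On dual torus bundles the Fourier-Mukai transform exchanges type IIA with type IIB structures, and refined Tseng-Yau with Bott-Chern cohomology.

Bedulli and Vannini \cite[Theorem 1]{BV} considered compact six-dimensional solvmanifolds with a left-invariant semi-flat IIA structure. Their mirrors are solvmanifolds with a left-invariant IIB structure, and \cite{BV} lists five families of such pairs together with their cohomological numbers. One would like to have this theorem with no homogeneity assumption: is every compact semi-flat supersymmetric pair, up to finite covers, a pair of tori or a member of that list?

We determine exactly when the answer is yes, and we show that in general it is no.

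\begin{theorem}\label{rigid}
Let $(X,\omega,\Omega)$ be a compact six-manifold with a semi-flat IIA structure over an oriented base $B$, and let $\cc X=TB/\Lambda$ be its mirror. The following are equivalent:
\begin{enumerate}[\rm(a)]
\item $\pi_1(X)$ is virtually solvable;
\item the affine structure of $B$ is complete;
\item a finite cover $B'$ of $B$ is a solvmanifold $\Gamma\backslash G$ with one of the left-invariant affine structures of table \ref{list};
\item $\cc X$ is finitely covered by a solvmanifold with a left-invariant IIB structure.
\end{enumerate}
If they hold, the dual torus bundles over $B'$ form a left-invariant supersymmetric mirror pair, which is a pair of tori or belongs to one of the five families of \cite{BV}.
\end{theorem}

\begin{theorem}\label{flex}
Let $\K$ be a totally real cubic field and let $n\geq2$. There is a compact semi-flat supersymmetric mirror pair $X\to B\leftarrow\cc X$ of real dimension six such that:
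\begin{enumerate}[\rm(a)]
\item the monodromy consists of units of $\K$ acting on its ring of integers;
\item $\pi_1(X)$ and $\pi_1(\cc X)$ surject onto a free group of rank $n$, so that no finite cover of $X$ or $\cc X$ is homotopy equivalent to a solvmanifold;
\item the semi-flat Bott-Chern numbers $h^{p,q}$ of $\cc X$, which equal the refined Tseng-Yau numbers $h_{TY}^{3-p,q}$ of $X$, satisfy
$$h^{1,0}=h^{2,0}=0,\qquad h^{1,1},\ h^{2,1},\ h^{3,1},\ h^{2,2},\ h^{3,2}\ \geq\ n.$$
\end{enumerate}
\end{theorem}

By contrast, every pair in \cite{BV} has $h^{2,0}\geq1$, and none of its numbers exceeds $7$. In section \ref{numbers} we express the seven numbers in terms of the topology of an arbitrary base.

By Theorem \ref{rigid} the bases in Theorem \ref{flex} are incomplete. Since they have a parallel volume form, they contradict Markus' conjecture (see \cite{DGH} for the known positive results), and we construct them in full detail. A base alone does not give a supersymmetric pair: Theorem \ref{rigid} already excludes some integral affine structures on $T^3$. What is needed is a positive divergence-free symmetric tensor of determinant one, and section \ref{stress} provides the tools to find it. We do not decide whether \emph{every} incomplete base carries such a tensor.

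Some related work should be recalled. Cavenaghi, Grama, Katzarkov and Martins \cite{CGKM} give Lie-theoretic criteria for mirror pairs in any dimension, for left-invariant structures over solvmanifolds. Complete affine $3$-manifolds are classified in \cite{FG}, and the integral ones in \cite{Ko}. Theorem \ref{rigid} rests on \cite{FG,GH}, on an identity used by Podest\`a and Raffero \cite{PR}, and on averaging as in \cite{Be}. In the proof of Theorem \ref{flex}, the duality argument is that of Sullivan \cite{Su} and Michelsohn \cite{Mi}. The determinant condition is a semi-flat form-type Calabi-Yau equation \cite{FWW}, which we solve by a corrugation in the sense of Gromov \cite{Gr}. The bases are obtained from a cover of the Borromean cone-manifold by the Ehresmann-Thurston deformation principle \cite{Th}, followed by a doubling inspired by Franks and Williams \cite{FW}.

\section{Preliminaries}

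\subsection{Affine structures and dual torus bundles}
All manifolds are connected. An affine manifold has \emph{parallel volume} if its transition maps have determinant $\pm1$. It is \emph{integral} if their linear parts preserve a lattice, and \emph{complete} if its developing map is a diffeomorphism.

The base $B$ of a Lagrangian torus bundle is integral affine. Conversely, if $\Lambda\subset TB$ is the parallel lattice, then $T^*B/\Lambda^*$ is such a bundle, with action-angle coordinates $(r_j,\theta_j)$ and $\omega=\sum d\theta_j\w dr_j$. The dual bundle $\cc X=TB/\Lambda$ has holomorphic coordinates $z_j=\cc\theta_j+ir_j$. If $B$ is an oriented $3$-manifold, $\cc\Omega=dz_1\w dz_2\w dz_3$ is globally defined. A form on any of these bundles is \emph{semi-flat} if its coefficients depend only on the $r_j$.

We use two known results.
\begin{enumerate}
\item[(GH)] A closed affine $d$-manifold with parallel volume, whose affine holonomy group is virtually polycyclic of Hirsch length at most $d$, is complete \cite[Theorem 3.5]{GH}.
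\item[(FG)] A closed complete affine $3$-manifold is finitely covered by $\Gamma\backslash G$, where $G$ is a connected solvable group of affine maps acting simply transitively on $\R^3$ and $\Gamma\subset G$ is a cocompact lattice \cite{FG}.
\end{enumerate}

\subsection{Supersymmetric structures}
As in \cite{BV}, an ${\rm SU}(3)$-structure $(\omega,\Omega)$ is normalized, that is, $\Omega$ has constant norm. It is of \emph{type IIA} if $d\omega=0$ and $d\,{\rm Re}\,\Omega=0$. It is of \emph{type IIB} if $d(\omega^2)=0$ and $d\Omega=0$. A \emph{semi-flat supersymmetric mirror pair} consists of semi-flat structures $(\omega,\Omega)$ of type IIA on $T^*B/\Lambda^*$ and $(\cc\omega,\cc\Omega)$ of type IIB on $TB/\Lambda$, such that $\Omega$ is the Fourier-Mukai transform of $e^{2\cc\omega}$.

\begin{definition}
A \emph{stress} on an affine manifold with parallel volume is a smooth positive definite section $P$ of $S^2TB$ with $(\dv P)^k:=\sum_j\partial_jP^{jk}=0$ in affine coordinates.
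\end{definition}

\begin{lemma}\label{dictionary}
Let $B$ be an oriented integral affine $3$-manifold.
\begin{enumerate}[\rm(i)]
\item If a Lagrangian torus bundle over $B$ has a semi-flat IIA structure, then $B$ has a stress.
\item A stress with $\det P=1$ determines a semi-flat supersymmetric mirror pair over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $g$ be the metric and $\psi={\rm Re}\,\Omega$. Every vector $V$ satisfies $\iota_V\psi\w\psi=\pm2*\iota_V\omega$, with a universal sign, as one checks on a basis vector of the flat model. For $V=\partial/\partial\theta_k$ the left side is closed, because $V$ preserves the closed form $\psi$. Hence $r_k$ is harmonic. The Riemannian volume has constant density in action-angle coordinates, so this says that $P^{jk}=g(dr_j,dr_k)$ is divergence-free.

(ii) Put $\eta_j=\sum_k(P^{-1})_{jk}dr_k$ and
$$\Omega=\bigwedge_{j=1}^3(d\theta_j+i\eta_j),\qquad \cc\omega=\sum_{j=1}^3d\cc\theta_j\w\eta_j .$$
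These forms complete $\omega$ and $\cc\Omega$ to ${\rm SU}(3)$-structures, which are normalized since $\det P=1$. They correspond under the Fourier-Mukai transform by \cite[Theorem 5.1]{LTY}. With sums over cyclic permutations,
$${\rm Re}\,\Omega=d\theta_1\w d\theta_2\w d\theta_3-\sum d\theta_1\w\eta_2\w\eta_3,\qquad
\cc\omega^2=-2\sum d\cc\theta_2\w d\cc\theta_3\w\eta_2\w\eta_3 .$$
Both are closed, since $\eta_2\w\eta_3=\sum_kP^{1k}\iota_{\partial_k}(dr_1\w dr_2\w dr_3)$ and cyclically.
\end{proof}

\section{Complete bases: proof of Theorem \ref{rigid}}

A left-invariant affine structure on a Lie group is encoded in the product $x\cdot y=\nabla_xy$ on its Lie algebra $\mathfrak g$. Write $L_xy=x\cdot y$ and $R_xy=y\cdot x$, so that $[x,y]=x\cdot y-y\cdot x$ and $[L_x,L_y]=L_{[x,y]}$. Table \ref{list} gives the nonzero products of the structures we need, with the names they have in \cite{BV}.

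\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|}
\hline
Affine structure & Nonzero products\\ \hline
flat & none\\ \hline
$\mathcal A_{(\R^3,\bowtie)}$ & $e_1\cdot e_2=e_2\cdot e_1=e_3$\\ \hline
$\mathcal A_{(\mathcal H_3(\R),0)}$ & $e_1\cdot e_2=e_3$\\ \hline
$\mathcal A_{(\mathcal H_3(\R),\bowtie,\lambda)}$, $\lambda\neq0,1$ & $e_1\cdot e_2=e_3$,\quad $e_2\cdot e_1=\lambda^{-1}e_3$\\ \hline
$\mathcal A_{(E(1,1),0)}$ & $e_1\cdot e_2=e_2$,\quad $e_1\cdot e_3=-e_3$\\ \hline
$\mathcal A_{(E(1,1),\bowtie)}$ & $e_1\cdot e_2=e_2$,\quad $e_1\cdot e_3=-e_3$,\quad $e_2\cdot e_3=e_3\cdot e_2=e_1$\\ \hline
\end{tabular}
\medskip
\caption{The complete bases, up to finite covers}\label{list}
\end{table}

\subsection{(a) implies (b)}
The group $\pi_1(B)$ is a quotient of $\pi_1(X)$. A virtually solvable fundamental group of a closed $3$-manifold is virtually polycyclic of Hirsch length at most $3$ \cite[\S1.11]{AFW}. Now apply (GH).

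\subsection{(b) implies (c)}
By (FG) we may assume $B=\Gamma\backslash G$. The determinant of the linear part is trivial on the cocompact subgroup $\Gamma$, hence on $G$. So the parallel volume is left-invariant and $\tr L_x=0$ for all $x$. Since $G$ is unimodular, left-invariant vector fields are divergence-free.

Write the stress given by Lemma \ref{dictionary} as $\sum P^{ab}e_a\otimes e_b$ in a left-invariant frame. Then
$$\sum e_a(P^{ab})\,e_b+\sum P^{ab}\,e_a\cdot e_b=0 .$$
Integrate the coefficients over $B$ and diagonalize the mean of $(P^{ab})$. This gives a basis $f_1,f_2,f_3$ of $\mathfrak g$ with
\begin{equation}\label{sumsq}
f_1\cdot f_1+f_2\cdot f_2+f_3\cdot f_3=0 .
\end{equation}

\emph{First case: every $L_x$ is nilpotent.} By Engel's theorem there is a left-invariant coframe with
$$\nabla\eta^1=0,\qquad\nabla\eta^2=\mu\otimes\eta^1,\qquad\nabla\eta^3=\nu\otimes\eta^2+\nu'\otimes\eta^1 .$$
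Flatness gives $d\mu=d\nu=0$ and $d\nu'=\nu\w\mu$. By \eqref{sumsq}, the covariant derivative of a left-invariant $1$-form is never a nonzero multiple of $\eta^1\otimes\eta^1$.

We claim that there are two independent parallel $1$-forms. This is clear if $\mu=0$. Otherwise $\mu$ is independent of $\eta^1$, so $d\eta^2=\mu\w\eta^1\neq0$, and we may take $\eta^3=\mu$. As $\nabla\mu$ is symmetric and $\nu$ is closed, $\nu=c\eta^1$ and $\nu'=c\eta^2+c'\eta^1$. The equation $d\nu'=\nu\w\mu$ gives $c=0$, and then \eqref{sumsq} gives $c'=0$. Thus $\mu$ is parallel, which proves the claim.

It follows that $x\cdot y=b(x,y)e_3$ for some vector $e_3\neq0$. From $\tr L_x=\tr{\rm ad}_x=0$ we get $b(x,e_3)=b(e_3,x)=0$, so $b$ is a bilinear form on the plane $\mathfrak g/\R e_3$. By \eqref{sumsq} its symmetric part is zero or indefinite. In a basis $e_1,e_2$ of isotropic vectors, after reordering and rescaling, we obtain one of the first four rows of table \ref{list}.

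\emph{Second case: some $L_x$ is not nilpotent.} The affine vector field $q\mapsto L_xq+x$ has no zero, because the action is free. So $L_x$ has eigenvalues $0,\pm\lambda$, with $\lambda\neq0$ real or imaginary. At some point the field takes a value in $\ker L_x$. After conjugating $x$ in $G$ we may therefore assume $x\cdot x=0$.

Applying $[L_x,L_y]=L_{[x,y]}$ to $x$ gives $[L_x,R_x]=-R_x^2$, whence $[L_x,R_x^k]=-kR_x^{k+1}$. Taking traces shows that $R_x$ is nilpotent, and so a power of ${\rm ad}\,L_x$ kills $R_x$. Since $L_x$ has distinct eigenvalues, $R_x$ commutes with it and must vanish. Hence $[L_x,L_y]=L_{x\cdot y}$, that is, $L_x$ is a derivation of the product.

For eigenvectors $e_\pm$ of $L_x$ we get $e_\pm\cdot e_\pm=0$, $e_+\cdot e_-=px$ and $e_-\cdot e_+=qx$. By Lie's theorem $L_{[e_+,e_-]}=(p-q)L_x$ is nilpotent, so $p=q$. If $\lambda$ is real, rescaling gives one of the last two rows. If $\lambda$ is imaginary, take $e_-=\bar e_+$. The $x$-component of the square of $ax+ze_++\bar ze_-$ is $2p|z|^2$, so \eqref{sumsq} forces $p=0$. Then $G$ acts by Euclidean isometries, and $B$ is finitely covered by a flat torus by Bieberbach's theorem.

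\subsection{Conclusion}
Assume (c). In every row of table \ref{list} we have $e_a\cdot e_a=0$, so $\sum e_a\otimes e_a$ is a left-invariant stress. A constant multiple of it has determinant one. As shown in \cite{BV}, the two torus bundles over $B'$ are compact quotients of $G\ltimes(\R^3)^*$ and $G\ltimes\R^3$. The forms of Lemma \ref{dictionary}(ii) are invariant under $G$ and under fiber translations, hence left-invariant. This gives (d) and the last assertion.

Finally, (d) implies that $\pi_1(B)$ is virtually solvable. Then so is $\pi_1(X)$, which is an extension of it by an abelian group. \qed

\section{Stresses on closed affine manifolds}\label{stress}

In this section $B$ is a closed affine $3$-manifold with parallel volume.

\subsection{An existence criterion}
A distributional $1$-form $\alpha$ on an affine manifold is \emph{monotone} if $\partial_j\alpha_k+\partial_k\alpha_j$ is positive semidefinite. In a convex chart its mollifications satisfy
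\begin{equation}\label{mono}
\alpha(q)(q'-q)\leq\alpha(q')(q'-q).
\end{equation}
Averaging in $q'$ against bump functions placed on both sides of $q$ in each coordinate direction, we bound the mollifications locally uniformly. So $\alpha$ is a locally bounded function, and \eqref{mono} holds along every geodesic segment joining two of its Lebesgue points. Uniformly bounded monotone maps are locally bounded in $BV$ \cite{AA}, hence precompact in $L^1_{\rm loc}$.

\begin{lemma}\label{HB}
If $B$ has no nonzero monotone form, then it has a stress.
\end{lemma}

\begin{proof}
The operator $\dv:\Gamma(S^2TB)\to\Gamma(TB)$ has surjective symbol. The kernel of its adjoint consists of forms with zero symmetrized derivative, so it is trivial. By elliptic theory $\dv$ has a continuous right inverse. It therefore maps the positive definite tensors onto an open convex cone. If this cone missed $0$, the Hahn-Banach theorem would give a distribution $\alpha$ with $\int\alpha(\dv P)<0$ for all positive definite $P$. Such an $\alpha$ is monotone and nonzero.
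\end{proof}

\subsection{Normalizing the determinant}
For a $2$-tensor $h$ set
\begin{equation}\label{curlcurl}
(\mathcal Dh)^{ij}=\sum\varepsilon^{iab}\varepsilon^{jcd}\,\partial_a\partial_ch_{bd}.
\end{equation}
If $h$ is symmetric, $\mathcal Dh$ is symmetric and divergence-free. Let $\sigma_\zeta(h)$ be obtained by replacing $\partial_a\partial_c$ with $\zeta_a\zeta_c$. For $\zeta\neq0$ the map $\sigma_\zeta$ sends $S^2T^*B$ onto $S^2(\ker\zeta)$. It sends positive definite tensors to nonzero positive semidefinite ones.

\begin{lemma}\label{normal}
Suppose that $B$ has a stress and a submersion $\varphi:B\to\R/2\pi\Z$. Then $B$ has a stress with $\det P=1$.
\end{lemma}

\begin{proof}
Scale the given stress $P_0$ so that $\det P_0>2$. Let $\xi=d\varphi$ and $W=\ker\xi$. Write $P_0=P'+P''$, where $P'=P_0\xi\otimes P_0\xi/P_0(\xi,\xi)$ and $P''\in S^2W$ is positive on $W$. The elements $Z\in S^2W$ that are traceless with respect to $P''$ form a plane bundle. It has a norm such that
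$$\det(P'+Z+aP'')=(a^2-|Z|^2)\det P_0 .$$
Choose sections $Z_1,\dots,Z_l$ of this bundle with no common zero, and put $Z(x,\theta)=\sum_kZ_k(x)\cos k\theta$.

For $|u|\leq\frac12$ let $\kappa=e^{-u}/\det P_0<1$. There is a unique $s=s(x,u)>0$ such that $\sqrt{\kappa+s^2|Z|^2}$ has mean $1$ in $\theta$, and $s$ is smooth by the implicit function theorem. The tensor
$$P_1(x,\theta,u)=P'+sZ+\sqrt{\kappa+s^2|Z|^2}\;P''$$
is positive definite with $\det P_1=e^{-u}$. The difference $P_1-P_0$ lies in $S^2W$ and has mean zero in $\theta$. So there is a smooth symmetric tensor $H(x,\theta,u)$, periodic in $\theta$, with $\sigma_\xi(\partial^2_\theta H)=P_1-P_0$.

Fix a Riemannian metric $h_0$ so large that $h_0+\partial_uH$ is positive definite. For a large integer $m$ and a small function $u$ on $B$ consider the divergence-free tensor
$$P[u]=P_0+m^{-2}\,\mathcal D\big(H(x,m\varphi(x),u(x))+u(x)h_0\big).$$
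In the rescaled coordinates $y=mx$ the chain rule gives
$$P[u]=P_1(x,m\varphi,u)+\mathcal R+m^{-1}\mathcal R'.$$
Here $\mathcal R$ and $\mathcal R'$ are polynomials in the first and second $y$-derivatives of $u$, with coefficients that are smooth functions of $(x,m\varphi,u,1/m)$. The polynomial $\mathcal R$ has no constant term, and its second-order part has symbol $\sigma_\zeta(h_0+\partial_uH)$.

Use the H\"older norms of the metric $m^2h_0$. Then $\mathcal F(u)=\log\det P[u]$ maps a ball of fixed radius in $C^{2,1/2}$ to $C^{0,1/2}$, with first and second derivatives bounded independently of $m$. We have $\mathcal F(0)=O(1/m)$. Since $\partial_u\log\det P_1=-1$,
$$\mathcal F'(0)v=\sum a^{jk}\partial_{y_j}\partial_{y_k}v+\sum b^j\partial_{y_j}v-\big(1+O(1/m)\big)v ,$$
where $a(\zeta,\zeta)=\tr\big(P[0]^{-1}\sigma_\zeta(h_0+\partial_uH)\big)$. This operator is uniformly elliptic and its coefficients are uniformly bounded in $C^{0,1/2}$. By the maximum principle and Schauder theory it is invertible, with inverse bounded independently of $m$. For large $m$ the inverse function theorem gives a solution $u=O(1/m)$ of $\mathcal F(u)=0$, which is smooth by elliptic regularity. Then $P[u]$ is the required stress.
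\end{proof}

\section{Affine 3-manifolds from a cube complex}\label{construction}

Throughout this section $i,j,k$ denote the indices $1,2,3$ in some order.

\subsection{A flat cone-manifold}
In the cube $[0,1]^3$ consider the three disjoint edges
$$E_1=\{r_2=0,\ r_3=1\},\quad E_2=\{r_3=0,\ r_1=1\},\quad E_3=\{r_1=0,\ r_2=1\}.$$
Let $F_{ij}$ be the face that contains $E_i$ and is orthogonal to $e_j$. It meets $E_j$ in a vertex and misses $E_k$.

Let $\mathcal C$ be the set of the $216$ arrays $c=(c_{ij})_{i\neq j}$ with entries in $\{0,1,-1\}$ and $c_{ij}\neq c_{ik}$. Let $\tau_{ij}$ be the involution of $\mathcal C$ that replaces $c_{ij}$ by the value different from both $c_{ij}$ and $c_{ik}$. Involutions with different first indices commute. The pair $\tau_{ij},\tau_{ik}$ generates a group of order $6$, which is simply transitive on the possible $i$-th rows.

Take one cube for each $c\in\mathcal C$, and glue the cubes $c$ and $\tau_{ij}c$ by the identity of $F_{ij}$. There are six cubes around each copy of an edge $E_i$, and four around every other edge. There are twelve cubes around an endpoint of a copy of $E_i$, and eight around every other vertex. The result is a closed $3$-manifold $N$, flat away from the link $L$ formed by the copies of the $E_i$.

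A component of $L$ in direction $j$ consists of four edges, traversed by crossing $F_{ij}$ and $F_{kj}$ alternately. We call this loop of four cubes a \emph{longitude}. The component has a neighborhood isometric to the product of $\R/4\Z$ with a disc in the cone $C$ of angle $3\pi$.

Put $M=N\setminus L$. Its linear holonomy consists of diagonal sign matrices. Let $\widehat M\to M$ be the finite cover that makes it trivial, and $\widehat N\to N$ the corresponding branched cover, whose cone angles are $6\pi$.

\subsection{The parameters}
Through its three real embeddings, the ring of integers of $\K$ is a lattice in $\R^3$. The group $U$ of totally positive units acts on it by diagonal matrices. By Dirichlet's theorem, the rational span $\mathfrak a_\Q$ of $\log U$ is dense in the plane $\{x_1+x_2+x_3=0\}$.

Set $a_{12}=a_{23}=a_{31}=1$ and $a_{21}=a_{32}=a_{13}=-2$. For small $\ep>0$ choose polynomials
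\begin{equation}\label{h}
h_{ij}(t)=\big(a_{ij}\ep+O(\ep^3)\big)t+\big(\tfrac32a_{ij}^2\ep^2+O(\ep^3)\big)t^2 .
\end{equation}
By density, the error terms can be chosen so that
\begin{equation}\label{rational}
h_{ij}(t)(e_i-e_j)-h_{kj}(t)(e_k-e_j)\in\mathfrak a_\Q\qquad\text{for }t=0,\pm1 .
\end{equation}
We regard $h_{ij}$ as the function $c\mapsto h_{ij}(c_{ij}c_{kj})$ on $\mathcal C$. It depends only on the $j$-th column of $c$.

The next lemma provides the side lengths of the deformed cubes.

\begin{lemma}\label{widths}
There are functions $w_1,w_2,w_3:\mathcal C\to\R$, tending to $1$ as $\ep\to0$, such that for all orderings $i,j,k$:
\begin{enumerate}[\rm(W1)]
\item $w_k$ is invariant under $\tau_{ij}$;
\item $e^{h_{ki}}\big(e^{-h_{jk}}w_k+(e^{-h_{jk}}w_k)\circ\tau_{jk}\big)$ is invariant under $\tau_{ki}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form of \eqref{h} is cyclically symmetric, so it is enough to treat $k=1$.

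Let $V$ be the space of functions on $\{0,\pm1\}$, with basis $1,t,t^2$. By (W1), $w_1$ amounts to six vectors $w^{pq}\in V\otimes V$. They are indexed by $(p,q)=(c_{12},c_{13})$, and each is a function of $(c_{21},c_{31})$. Let $Q$ be multiplication by $t$, let $(Sv)(t)=\sum_{s\neq t}v(s)$, and put $T=S^{-1}QS$. Define
\begin{align*}
\mathcal A_p&=e^{h_{31}(Q\otimes Q)}\big(1\otimes e^{h_{12}(pT)}\big)e^{-h_{31}(Q\otimes Q)},\\
\mathcal B_q&=e^{h_{21}(Q\otimes Q)}\big(e^{h_{13}(qT)}\otimes1\big)e^{-h_{21}(Q\otimes Q)}.
\end{align*}
For $i=2$ the function in (W2) is $(1\otimes e^{h_{12}(pQ)}S)e^{-h_{31}(Q\otimes Q)}w^{pq}$, evaluated at $(c_{21},c_{32})$. The case $i=3$ is similar. So (W2) says that $\mathcal A_pw^{pq}$ is independent of $p$ and $\mathcal B_qw^{pq}$ is independent of $q$.

Let $\iota$ be the involution of $V\otimes V$ that changes the signs of both variables. Its even and odd subspaces have dimensions $5$ and $4$. We have $\mathcal A_0=\mathcal B_0=1$, $\iota\mathcal A_p\iota=\mathcal A_{-p}$ and $\iota\mathcal B_q\iota=\mathcal B_{-q}$. Write $\mathcal A=\mathcal A_1$ and $\mathcal B=\mathcal B_{-1}$. Given $w\in V\otimes V$, put
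$$w^{1,-1}=w,\qquad w^{0,-1}=\mathcal Aw,\qquad w^{1,0}=\mathcal Bw,\qquad w^{-p,-q}=\iota w^{pq}.$$
Then (W2) holds if and only if $\mathcal{AB}w$ and $\mathcal{BA}w$ are even. With $u=\mathcal{BA}w$, we need an even vector $u$ such that $\mathcal{ABA}^{-1}\mathcal B^{-1}u$ is even. These are four linear equations in five unknowns, so a unit solution $u_\ep$ exists. Since $\mathcal A,\mathcal B\to1$, it remains to show that every limit of the $u_\ep$ is a constant function; a rescaling then gives $w_1\to1$.

Conjugate by $e^{-h_{31}(Q\otimes Q)}$, which commutes with $\iota$ and tends to $1$. Then $\mathcal A=e^{\mathfrak a}$ and $\mathcal B=e^{\mathfrak b}$ with
$$\mathfrak a=1\otimes h_{12}(T),\qquad \mathfrak b=e^{-\mathfrak c}\big(h_{13}(-T)\otimes1\big)e^{\mathfrak c},$$
where $\mathfrak c=3\ep\,Q\otimes Q+O(\ep^2)$ commutes with $\iota$. Up to $O(\ep^3)$ in the coefficients, $h_{12}(T)=\ep T+\frac32\ep^2T^2$ and $h_{13}(-T)=2\ep T+6\ep^2T^2$. For endomorphisms $Y,Z$ of $V$,
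\begin{equation}\label{bracket}
\big[1\otimes Z,\ e^{-\mathfrak c}(Y\otimes1)e^{\mathfrak c}\big]=3\ep\,[Y,Q]\otimes[Z,Q]+O(\ep^2).
\end{equation}
In particular $[\mathfrak a,\mathfrak b]=O(\ep^3)$, and the Baker-Campbell-Hausdorff formula gives
\begin{equation}\label{BCH}
\mathcal{ABA}^{-1}\mathcal B^{-1}=1+[\mathfrak a,\mathfrak b]+\tfrac12[\mathfrak a+\mathfrak b,[\mathfrak a,\mathfrak b]]+O(\ep^5).
\end{equation}

We extract the part of \eqref{BCH} that anticommutes with $\iota$. In $\mathfrak a$ and $\mathfrak b$ the terms linear in $T$ anticommute with $\iota$, and the quadratic ones commute with it. Put $R=[T,Q]$. By \eqref{bracket}, the coefficient of $\ep^4$ coming from $[\mathfrak a,\mathfrak b]$ is
$$9R\otimes(TR+RT)+18(TR+RT)\otimes R,$$
and there is no term of lower order. Since $[\mathfrak a,\mathfrak b]=6\ep^3R\otimes R+O(\ep^4)$, the double bracket contributes
$$3R\otimes(TR-RT)+6(TR-RT)\otimes R .$$
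With $Y=2TR+RT$, the anticommuting part is therefore
$$6\ep^4\,(R\otimes Y+2Y\otimes R)+O(\ep^5).$$

Using $t^3=t$, a direct computation gives the following images.
$$\begin{array}{c|ccccc}
 & S & T & R & Y & E=R^{-1}Y\\ \hline
1 & 2 & -2t & 3t^2-1 & 0 & 0\\
t & -t & t^2-1 & -t & 2-3t^2 & 1-3t^2\\
t^2 & 2-t^2 & -t & 2t^2-1 & t & -t
\end{array}$$
So $R$ is invertible, and $E$ has eigenvalues $0,\pm\sqrt3$, with the constants as its kernel. Any limit of the $u_\ep$ lies in the kernel of $1\otimes E+2E\otimes1$. This kernel consists of the constants.
\end{proof}

\subsection{The deformed affine structure}
Attach to $c\in\mathcal C$ a copy $\R^3_c$ of $\R^3$ containing the box $\prod_k[0,w_k(c)]$. Let $E_i(c)$ be the line through the edge of this box that corresponds to $E_i$.

For $c'=\tau_{ij}c$ let $g:\R^3_c\to\R^3_{c'}$ be the affine map that takes $E_i(c)$ to $E_i(c')$ and $E_j(c)$ to $E_j(c')$, and has linear part
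\begin{equation}\label{linear}
e_i\mapsto\lambda e_i,\qquad e_j\mapsto-\lambda^{-1}e_j,\qquad e_k\mapsto e_k,\qquad\lambda=e^{h_{ij}(c)-h_{ij}(c')}.
\end{equation}
The two lines impose one condition on each of the coordinates $r_i,r_j$ and two conditions on $r_k$. The latter are compatible by (W1). The map attached to the opposite crossing is $g^{-1}$. At $\ep=0$ we recover the reflections that define the flat structure of $M$.

\begin{lemma}\label{holonomy}
For small $\ep$ these maps define a flat affine bundle over $M$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The linear holonomy is diagonal. The vector of logarithms of the moduli of its entries lies in $\mathfrak a_\Q$.
\item The holonomy of a suitably oriented longitude in direction $j$ preserves $E_j(c)$. Its multiplier is larger than $1$ on $e_j$ and lies in $(0,1)$ on $e_i$ and $e_k$.
\item The holonomy of a meridian of $L$ is the half-turn about the corresponding line.
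\end{enumerate}
\end{lemma}

\begin{proof}
We must show that the holonomy around an edge not in $L$ is trivial. The two faces at such an edge have different first indices and different second indices. Crossing one of them does not change the entries that determine \eqref{linear} for the other. So the linear part is trivial.

For the translation part consider the coordinate $r_1$; the others are symmetric. The $r_1$-axis of $\R^3_c$ has two marked points at distance $w_1(c)$, namely the coordinates $m_2$ of $E_2(c)$ and $m_3$ of $E_3(c)$. Crossing $F_{23}$ or $F_{32}$ preserves both marks. Crossing $F_{12}$ or $F_{21}$ preserves $m_2$, and crossing $F_{13}$ or $F_{31}$ preserves $m_3$. If the two faces preserve a common mark, the holonomy has a fixed point and is trivial.

The only other edges outside $L$ are $F_{12}\cap F_{31}$ and $F_{13}\cap F_{21}$. For the first, let $c'=\tau_{31}c$. Measured in $\R^3_c$, the marks $m_2$ of $c$ and $c'$ are at distance
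$$d(c)=w_1(c)+e^{h_{31}(c)-h_{31}(c')}w_1(c').$$
Crossing $F_{12}$ preserves the marks $m_2$ and multiplies lengths by $e^{h_{12}(c)-h_{12}(\tau_{12}c)}$. So the holonomy is trivial if and only if $e^{h_{12}}d$ is invariant under $\tau_{12}$. As $h_{31}$ is invariant under $\tau_{12}$, this is (W2). The second edge is treated in the same way.

(i) Crossing $F_{ij}$ contributes $(h_{ij}(c)-h_{ij}(c'))(e_i-e_j)$ to the logarithm. For each $j$ choose one $k\neq j$, and subtract the coboundary of the function $h_{kj}(e_k-e_j)$ on $\mathcal C$. The crossings of $F_{kj}$ then contribute $0$, and those of $F_{ij}$ contribute differences of the vectors \eqref{rational}.

(ii) Along the longitude $c_{ij}$ alternates between two values $x,x'$, and $c_{kj}$ between two values $y,y'$. By \eqref{h} and \eqref{linear}, the logarithms of the multipliers on $e_i$ and $e_k$ are
$$\ep\,a_{ij}(x-x')(y-y')+O(\ep^2)\qquad\text{and}\qquad-\ep\,a_{kj}(x-x')(y-y')+O(\ep^2).$$
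They have the same sign, because $a_{ij}a_{kj}<0$. The three multipliers are positive and have product $1$. Each of the four crossings preserves the lines $E_j$.

(iii) Around a copy of $E_i$ the entries $c_{ij}$ and $c_{ik}$ each run once through the three values, so the factors $\lambda$ cancel. The holonomy preserves $E_i(c)$, and is thus a half-turn followed by a translation along this line. It commutes with the holonomy of the longitude, so by (ii) the translation is zero.
\end{proof}

We now construct a developing section of this bundle. For each vertex $v$ of $N$ choose a cube $c_v$ containing it. Develop the flat structure of the open star of $v$, minus $L$, starting from $c_v$, and compose with $\diag(w_1(c_v),w_2(c_v),w_3(c_v))$. The holonomy of this set is trivial or, by (iii), a half-turn with respect to which our map is equivariant. So we get a local section $\sigma_v$.

Choose a partition of unity $\rho_v$ on $N$, subordinate to the open stars and smooth on $M$, which near $L$ depends only on the coordinate $t$ along $L$. Put $\sigma=\sum\rho_v\sigma_v$. In flat charts $\sigma(r)=\sum\rho_v(r)G_v(r)$, where the $G_v$ are affine maps with diagonal linear part that tend to the identity as $\ep\to0$. Hence $\sigma$ tends to the identity with all derivatives, uniformly on $M$. For small $\ep$ it defines an affine structure $M_\ep$ with parallel volume, whose holonomy is given by Lemma \ref{holonomy}.

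Near $L$ the maps $G_v$ preserve the axis. So in coordinates $(t,\zeta)\in\R\times C$ on the cyclic cover of a tube around a component,
\begin{equation}\label{tube}
\sigma(t,\zeta)=\big(x(t),\,A(t)\zeta\big),\qquad x'(t)\neq0 .
\end{equation}
Here $A(t)$ is a positive diagonal $2\times2$ matrix, acting on each of the six quadrants of $C$.

\subsection{Closing up}
Fix a component of $L$, and put the origin at the fixed point of its longitude holonomy $\gamma=\diag(\lambda,\mu,\nu)$, where $\lambda>1>\mu,\nu>0$. Then $x(t+4)=\lambda x(t)$. Since $x$ is strictly monotone, it cannot vanish. After a change of sign it maps $\R$ onto $(0,\infty)$.

Let $C^*=C\setminus\{0\}$. The contractions $\diag(\mu^s,\nu^s)$ act on $C^*$, and each orbit crosses the unit circle once, transversally. Define $\rho:C^*\to(0,\infty)$ by $\rho=1$ on this circle and $\rho(\diag(\mu^s,\nu^s)\zeta)=\lambda^{-s}\rho(\zeta)$. The function $x\rho$ on $\R\times C^*$ is invariant under the group $\gamma^s$. Together with the projection to the torus $C^*/\gamma$, it gives a diffeomorphism
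$$(\R\times C^*)/\gamma\ \cong\ \R\times(C^*/\gamma).$$
By \eqref{tube}, for small $\delta$ the sets $\{0<x\rho<\delta\}/\gamma$ are affinely identified with a basis of punctured neighborhoods of our component. Indeed, on the fundamental domain $1\leq x\leq\lambda$ one has $x\rho\to0$ if and only if $\zeta\to0$.

Take two copies of $M_\ep$, and for each component of $L$ take the affine collar $\{|x\rho|<\delta\}/\gamma$. Attach the first copy along $x>0$, and the second along $x<0$ by means of $x\mapsto-x$. We obtain a closed affine manifold $DM_\ep$ with parallel volume. Topologically it is the double of the exterior of $L$. Since the gluing only introduces signs, Lemma \ref{holonomy}(i) holds for $DM_\ep$ too.

\begin{lemma}\label{topology}
The group $\pi_1(DM_\ep)$ surjects onto a free group of rank $4$, and a finite cover of $DM_\ep$ has a submersion to the circle.
\end{lemma}

\begin{proof}
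Consider the complete bipartite graph $K_{3,3}$ on two copies of $\{0,\pm1\}$. Map the cube $c$ onto the edge $(c_{21},c_{31})$ by the coordinate $r_1$, sending $F_{31}$ to the vertex $c_{21}$ and $F_{21}$ to the vertex $c_{31}$. This defines a map $N\to K_{3,3}$. Its fibers are connected, because $\tau_{12},\tau_{13},\tau_{23},\tau_{32}$ act transitively on the arrays with given $(c_{21},c_{31})$. So $\pi_1(N)$ surjects onto $\pi_1(K_{3,3})$, which is free of rank $4$. The maps $\pi_1(DM_\ep)\to\pi_1(M)\to\pi_1(N)$, given by folding and inclusion, are onto as well.

The flat holonomy of $\widehat M$ consists of integral translations. So $r_1+r_2+r_3$ defines a submersion $\widehat M\to\R/\Z$. On a tube it has the form $\pm t+f(\zeta)$, and cutting off $f$ makes it equal to $\pm t$ near the axis without creating critical points.

Now let $t'=-4\log\rho/\log\lambda$. Both $t$ and $t'$ increase by $4$ under $\gamma$, and both have positive derivative along the orbits of $\gamma^s$, on which $x\rho$ is constant. Replace $t$ by $\chi(x\rho)\,t+(1-\chi(x\rho))\,t'$, where $\chi$ is a cutoff vanishing near $0$. The result is still a submersion. Near $x=0$ it does not depend on $x$, so it extends to the double of $\widehat M$, which is a finite cover of $DM_\ep$.
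\end{proof}

\section{Proof of Theorem \ref{flex}: mirror pairs over incomplete bases}

\begin{prop}\label{nomono}
For all sufficiently small $\ep>0$, the manifold $M_\ep$ has no nonzero monotone form.
\end{prop}

\begin{proof}
We measure forms with the flat metric. We first show that there are a compact set $M_0\subset M$ and a constant $C_0$, independent of small $\ep$, such that every monotone form on $M_\ep$ satisfies
\begin{equation}\label{sup}
\|\alpha\|_{L^\infty(M)}\leq C_0\|\alpha\|_{L^1(M_0)} .
\end{equation}

Pull $\alpha$ back to $\widehat M$. By \eqref{tube}, we can cover $\widehat N$ by finitely many open sets which, after a rescaling, develop onto the ball of radius $3$. Each does so either diffeomorphically or as a triple cover branched along a diameter. We may assume that the preimages of the unit balls still cover $\widehat N$. We may also assume that the charts converge as $\ep\to0$, so that their Euclidean norms are uniformly equivalent to the flat one.

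Let $q$ be a Lebesgue point lying over a point $\bar q$ of the unit ball. Consider the points $z$ of the large ball that satisfy $\alpha(q)(z)\geq2|\alpha(q)|$ and are at distance at least $1/10$ from the diameter. Their volume is bounded below by a positive constant. For almost every such $z$, the segment from $\bar q$ to $z$ misses the diameter and lifts to a geodesic from $q$ to a Lebesgue point $q'$. By \eqref{mono},
$$|\alpha(q)|\leq\alpha(q)(z-\bar q)\leq\alpha(q')(z-\bar q)\leq4|\alpha(q')| .$$
Integrating in $z$ gives \eqref{sup}.

Suppose now that there are nonzero monotone forms $\alpha_\ep$ along a sequence $\ep\to0$. Normalize them by $\|\alpha_\ep\|_{L^\infty}=1$. A subsequence converges in $L^1_{\rm loc}(M)$ to a bounded form $\alpha$, which is monotone for the flat structure. By \eqref{sup}, $\alpha\neq0$.

The trace of the symmetrized derivative of $\alpha$ is the nonnegative measure $\dv\alpha$. Since $L$ has codimension two, there are cutoffs $\chi_r$ vanishing near $L$, with $\chi_r\to1$ and $\int|d\chi_r|\to0$. Testing against them shows that $\dv\alpha=0$. So the symmetrized derivative vanishes, and $\alpha$ is dual to a Killing field. This field develops to $q\mapsto a+b\times q$ and is invariant under the flat holonomy. The longitudes act by translations in three independent directions, so $b=0$. The meridians act by half-turns in three directions, so $a=0$. This is a contradiction.
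\end{proof}

Fix $\ep$ small enough for all the preceding statements. A monotone form on $DM_\ep$ is locally bounded and vanishes on both copies of $M_\ep$, so it is zero. By Lemma \ref{HB}, $DM_\ep$ has a stress, and so does each of its finite covers.

By Lemma \ref{holonomy}(i), the logarithms of the moduli of the linear holonomy form a finitely generated subgroup of $\mathfrak a_\Q$. Hence a finite index subgroup of $\pi_1(DM_\ep)$ has linear holonomy in $U$. Together with Lemma \ref{topology}, this gives a finite cover $B\to DM_\ep$ such that:
\begin{itemize}
\item the linear holonomy of $B$ lies in $U$;
\item $B$ has a submersion to the circle;
\item $\pi_1(B)$ surjects onto a free group of rank $n$.
\end{itemize}
For the last point we use that a free group of rank $4$ has finite index subgroups of arbitrarily large rank.

The ring of integers of $\K$ defines a parallel lattice $\Lambda\subset TB$, so $B$ is an oriented integral affine manifold. By Lemma \ref{normal} it has a stress of determinant one. By Lemma \ref{dictionary}(ii), $X=T^*B/\Lambda^*$ and $\cc X=TB/\Lambda$ form a semi-flat supersymmetric mirror pair, and (a) holds. Both fundamental groups surject onto $\pi_1(B)$, whereas a compact solvmanifold has solvable fundamental group. This proves (b).

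The monodromy contains a nontrivial power of $\gamma$, which has no eigenvalue $1$. So $B$ has no nonzero parallel vector field or $1$-form. Moreover $b_1(B)\geq n$. Statement (c) now follows from Proposition \ref{diamond} below. \qed

\section{Table of mirror numbers}\label{numbers}

Let $h^{p,q}$ be the dimension of the space of $d$-closed semi-flat $(p,q)$-forms on $\cc X$, modulo $\partial\bar\partial$ of semi-flat forms. By \cite[Theorem 6.7]{LTY} it equals the refined Tseng-Yau number $h^{3-p,q}_{TY}$ of $T^*B/\Lambda^*$. Conjugation gives $h^{p,q}=h^{q,p}$, and $h^{0,0}=h^{3,0}=h^{3,3}=1$.

For a local system $\mathcal V$ on $B$ write $h^k(\mathcal V)=\dim H^k(B;\mathcal V)$. We use the local systems $T$ and $T^*$ of parallel vector fields and $1$-forms, ${\rm Aff}$ of affine functions, and ${\rm Kil}$ of $1$-forms with zero symmetrized derivative.

\begin{prop}\label{diamond}
Let $B$ be a closed oriented integral affine $3$-manifold. Put $b=b_1(B)$ and $v=h^0(T)$, and let $e$ be the dimension of the space of exact parallel $2$-forms. The remaining seven numbers are as follows.
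$$\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|c|c|c|c|c|c|}
\hline
h^{1,0}&h^{2,0}&h^{1,1}&h^{2,1}&h^{3,1}&h^{2,2}&h^{3,2}\\ \hline
h^0(T^*)&v&h^1({\rm Aff})+v&b+h^1(T)-v+e&b&b+h^2({\rm Kil})&b+e\\ \hline
\end{array}$$
If $B$ has no nonzero parallel vector field or $1$-form, the first two vanish and the other five are at least $b$.
\end{prop}

\begin{proof}
Semi-flat $(p,q)$-forms are the sections of the complexification of $\Lambda^pT^*B\otimes\Lambda^qT^*B$. Up to nonzero constants, $\partial$ and $\bar\partial$ are the exterior derivatives in the first and second factor. We identify $\Lambda^2T^*B$ with $TB$, and $\Lambda^3T^*B$ with the trivial bundle, through the parallel volume. Recall that the divergences of vector fields are the functions of mean zero.

A $(p,0)$-form is closed if and only if it is parallel. This gives $h^{1,0}$ and $h^{2,0}$. In bidegree $(3,1)$ we obtain the closed $1$-forms on $B$ modulo the forms $d\dv Y$, so $h^{3,1}=b$.

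In bidegree $(3,2)$ we obtain the closed $2$-forms modulo the forms $d\beta$, where $\beta$ is the divergence of a section of $TB\otimes T^*B$. By elliptic theory, these $\beta$ are the $1$-forms with $\int\beta(Y)=0$ for all parallel $Y$. The quotient of the exact $2$-forms by these $d\beta$ is therefore dual to the space of parallel $Y$ that integrate to zero against all closed $1$-forms. By Poincar\'e duality this space has dimension $e$, so $h^{3,2}=b+e$.

A $(2,1)$-form is a $TB$-valued $1$-form $\phi$. It is closed if and only if $d^\nabla\phi=0$ and $\tr\phi$ is constant. The $\partial\bar\partial$-exact ones are the forms $\nabla Y$ with $Y$ corresponding to an exact $2$-form. The map $\phi\mapsto[\phi]\in H^1(B;T)$ is onto, since $\tr\nabla Y=\dv Y$. Its kernel is $H^2(B)$ modulo the classes of parallel $2$-forms, which has dimension $b-(v-e)$.

In bidegrees $(1,1)$ and $(2,2)$ the quotient splits into a symmetric and a skew part. A closed skew $(1,1)$-form is parallel, which contributes $v$. Closed symmetric ones are locally Hessians, and modulo global Hessians they give $H^1(B;{\rm Aff})$.

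On $(1,1)$-forms $\partial\bar\partial$ is a multiple of the operator \eqref{curlcurl}. The skew part in bidegree $(2,2)$ is again the space of closed $1$-forms modulo the forms $d\dv Y$, and contributes $b$. The symmetric part is $H^2(B;{\rm Kil})$, because the complex
$$T^*B\xrightarrow{\ {\rm Sym}\nabla\ }S^2T^*B\xrightarrow{\ \mathcal D\ }S^2TB\xrightarrow{\ \dv\ }TB$$
is a fine resolution of ${\rm Kil}$ \cite{Ca}.

Finally, if $h^0(T^*)=0$, the sequence $0\to\R\to{\rm Aff}\to T^*\to0$ shows that $h^1({\rm Aff})\geq b$. If $v=0$, then $e=0$. The last assertion follows.
\end{proof}

\end{document}
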